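\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Bd}{Bd}
\DeclareMathOperator{\rad}{rad}
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\T{\mathbb{T}}\def\F{\mathbb{F}}
\def\E{\mathbb{E}}\def\PP{\mathbb{P}}
\def\cO{\mathcal{O}}\def\cV{\mathcal{V}}\def\cP{\mathcal{P}}\def\cT{\mathcal{T}}
\def\cN{\mathcal{N}}\def\cG{\mathcal{G}}\def\cF{\mathcal{F}}\def\cE{\mathcal{E}}
\newcommand{\Hg}{\mathrm{H}}
\newcommand{\ent}{\mathsf{H}}
\newcommand{\eps}{\varepsilon}

\title{Homological Percolation: Sharp and Strictly Ordered Thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

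\begin{document}
\maketitle

\begin{abstract}
We consider the union of balls of radius $r$ around a Poisson process of rate $n$ in the flat $d$-torus, with $nr^d=\lambda$ fixed. For every $1\le k\le d-1$ and every field of coefficients, we prove that all the giant $k$-cycles appear at a single value $\lambda_k$, and that $\lambda_c=\lambda_1<\lambda_2<\cdots<\lambda_{d-1}=\bar\lambda_c$, where $\lambda_c,\bar\lambda_c$ are the critical values for occupied and vacant percolation. This proves the conjecture of Bobrowski and Skraba in full. We also find the exact order of the exponential decay on both sides of each threshold.
\end{abstract}

\section{Introduction}

A union of small random balls can wrap around a torus in several ways. It may contain a noncontractible loop, a closed surface that bounds nothing, or in general a $k$-cycle that is nonzero in the homology of the torus. Bobrowski and Skraba \cite{BS} called these \emph{giant $k$-cycles}, and proposed their appearance as a higher-dimensional counterpart of percolation.

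Let $\cO_r$ be the union of the balls of radius $r$ around a Poisson process of rate $n$ in $\T^d$, where $nr^d=\lambda$. Write $E_k$ for the event that $\cO_r$ contains a giant $k$-cycle, and $A_k$ for the event that it contains a representative of every class in $\Hg_k(\T^d)$. The main theorem of \cite{BS} gives values $\lambda_{0,k}\le\lambda_{1,k}$ such that $E_k$ is exponentially unlikely in $n^{1/d}$ below the first, and the failure of $A_k$ is exponentially unlikely above the second. The two values were shown to agree for $k=1$. It was conjectured there that they always agree, that they increase strictly with $k$, and that the last one is the threshold $\bar\lambda_c$ for vacant percolation.

We prove this conjecture, with the optimal rates of decay. There are values $\lambda_c=\lambda_1<\cdots<\lambda_{d-1}=\bar\lambda_c$ such that:
\begin{itemize}
\item[(a)] If $\lambda<\lambda_k$ then $\PP(E_k)=\exp(-\Theta(n^{k/d}))$.
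\item[(b)] If $\lambda>\lambda_k$ then $1-\PP(A_k)=\exp(-\Theta(n^{(d-k)/d}))$.
\end{itemize}

The obstacle for $1<k<d-1$ is that neither the cycles nor their duals are paths, and two surfaces cannot be joined by a local modification. We avoid joining them. We show that when the configuration in a large box is resampled, every cycle can be rerouted near the box, at the price of a small increase in $\lambda$. This lets us copy a cycle from one configuration to another. We then copy a periodic giant cycle, and also a slightly compressed version of it with one extra period. Their difference is a giant cycle that lies only where the compression takes place, and so can be steered around bad regions.

\paragraph{Related work.}
The closest work after \cite{BS} is that of Duncan, Kahle and Schweinhart \cite{DKS} on plaquette and permutohedral percolation. Under a restriction on the characteristic of the field, they obtain a sharp threshold \emph{function} of the size of the torus for every $k$, and strict inequalities between the upper limits of these functions. They prove convergence for $k=1$, for $k=d-1$, and by self-duality for $k=d/2$. Schweinhart and Shuman \cite{SS} treat $k=d/2$ for Voronoi percolation, which is also self-dual. Gorski \cite{Go} extends the case $k=1$ of \cite{BS} to Riemannian manifolds, and lists sharpness for higher $k$ as open. A sharp transition for a different notion, infinite tubes, is proved in \cite{KBS}. The inequality $\lambda_c<\bar\lambda_c$ for $d\ge3$ is due to Sarkar \cite{Sa}.

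Our rerouting statement plays the role of the sprinkled uniqueness results for paths \cite{GM,BT}. Its proof uses a boundary-to-volume count in the spirit of \cite{AKN,BuK}, a version of Talagrand's influence inequality \cite{Ta} for subspaces (see \cite{CE} for other non-scalar versions), and the global hypercontractivity of \cite{KLLM,KLM}. The idea that a large group of symmetries sharpens a threshold beyond Talagrand's bound goes back to Bourgain and Kalai \cite{BoK}. Here the symmetries are approximate ones, namely small deformations of space. For the strict inequalities we compare the torus with a slice, as in \cite{BS,DKS}, using the method of Aizenman and Grimmett \cite{AG}.

\paragraph{Applied topology.}
In the filtration $\{\cO_r\}_{r\ge0}$ there are $\binom dk$ persistent $k$-cycles that represent the torus itself. The results of \cite{BS} show that their birth radii are of order $n^{-1/d}$. By (a) and (b), each of these radii, multiplied by $n^{1/d}$, converges in probability to $\lambda_k^{1/d}$. In particular, different degrees are born at asymptotically distinct scales.

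\section{Preliminaries}

\subsection{Homology}

Coefficients are taken in an arbitrary fixed field $\F$, and we refer to \cite{Ha} for background. Let $\T_L=\R^d/L\Z^d$ and $\T^d=\T_1$. The space $\Hg_k(\T_L)$ has a basis $\{e_J: J\subset\{1,\dots,d\},\ |J|=k\}$ given by the coordinate subtori. A cycle is \emph{giant} if its class in this space is nonzero. We use the following duality.

\begin{lem}[{\cite[Section 4.2]{BS}}]\label{lem:duality}
If $X$ is a finite union of closed balls in a flat $d$-torus $\T$, then
\[
\rank\big(\Hg_k(X)\to\Hg_k(\T)\big)+\rank\big(\Hg_{d-k}(\T\setminus X)\to\Hg_{d-k}(\T)\big)=\binom dk .
\]
\end{lem}

For subspaces $X,Y$ of a finite-dimensional vector space, we measure the failure of $X\subset Y$ by
\[
[X:Y]:=\dim(X+Y)-\dim Y=\dim X-\dim(X\cap Y).
\]
It satisfies $[X:Z]\le[X:Y]+[Y:Z]$ and $[X:Y]=[Y^\perp:X^\perp]$, where $\perp$ denotes the annihilator.

\subsection{Continuum percolation}

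For a set $S$, let $B_r(S)$ be the union of the closed balls of radius $r$ around its points. Consider $B_1(\cP)$ for a Poisson process $\cP$ of rate $\lambda$ in $\R^d$. Then $\lambda_c$ is the infimum of the rates at which the origin lies in an unbounded component with positive probability, and $\bar\lambda_c$ is the supremum of the rates at which this holds for the complement.

Let $\cP_n$ be a Poisson process of rate $n$ in $\T^d$, and put $\cO_r=B_r(\cP_n)$ and $\cV_r=\T^d\setminus\cO_r$. The events $E_k$ and $A_k$ say that $\Hg_k(\cO_r)\to\Hg_k(\T^d)$ is nonzero and surjective, respectively. The events $\bar E_k,\bar A_k$ are defined in the same way for $\cV_r$. By Lemma \ref{lem:duality},
\begin{equation}\label{eq:dual}
E_k^c=\bar A_{d-k},\qquad A_k^c=\bar E_{d-k}.
\end{equation}
We need the following part of the main theorem of \cite{BS}.

\begin{thm}[\cite{BS}]\label{thm:BS}
Let $nr^d=\lambda$ and $1\le k\le d-1$. If $\lambda<\lambda_c$ then $\PP(E_k)\to0$. If $\lambda>\bar\lambda_c$ then $\PP(A_k)\to1$. If $\lambda>\lambda_c$ then $\PP(A_1)\to1$.
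\end{thm}

\subsection{Product measures}

Let $\xi_q$ be a random subset of a finite set, containing each element independently with probability $q$. Write $\nabla_xf(\xi)=f(\xi\cup\{x\})-f(\xi\setminus\{x\})$, and let $\hat f(S)$ be the Fourier--Walsh coefficients of $f$. An element is \emph{pivotal} for a function if switching it changes the value.

Hypercontractivity for the biased cube \cite{DS}, followed by H\"older's inequality, shows that if $f$ vanishes outside an event of probability $\theta$, then
\begin{equation}\label{eq:hyper}
\sum_Se^{-\tau|S|}\hat f(S)^2\le\theta^{\tanh(\tau/K_q)}\,\E f^2\qquad(\tau\ge0),
\end{equation}
where $K_q$ is a universal constant times $\log\frac1{q(1-q)}$.

We also use three elementary inequalities. If $0\le\nabla_xg\le1$ for all $x$, then Hoeffding's lemma, applied one coordinate at a time, gives
\begin{equation}\label{eq:hoeff}
\beta^{-1}\log\E e^{\beta g(\xi_q)}\le\E g(\xi_{q+\beta})\qquad(0<\beta\le1-q).
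\end{equation}
Next, let $Z$ be a finite-valued variable coupled with $\xi$, let $\ent(Z)$ be its Shannon entropy, and put $\Phi(z)=\beta^{-1}\log\E e^{\beta g_z(\xi)}$ for some functions $g_z$. By Jensen's inequality,
\begin{equation}\label{eq:DV}
\E g_Z(\xi)\le\E\Phi(Z)+\ent(Z)/\beta .
\end{equation}
Finally, if $Z$ is a function of $\xi$, then the chain rule and independence give
\begin{equation}\label{eq:entropy}
\ent(Z)\le\sum_x\ent\big(Z\mid\xi\setminus\{x\}\big)\le\sum_x\PP(x\text{ is pivotal for }Z).
\end{equation}

The last tool is a logarithmic Sobolev form of global hypercontractivity \cite{KLLM,KLM}. We prove it in Appendix \ref{sec:app}. The point is that the constant does not depend on the factors.

\begin{lem}\label{lem:LSI}
Let $F>0$ be a function of finitely many independent finite-valued variables $(y_i)$. Suppose that $\E F^2=1$ and $\E(F^2\mid y_i,\,i\in S)\le e^{|S|}$ for every $S$. Then
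\[
\Ent(F^2):=\E F^2\log F^2\le6\sum_i\E\Var_{y_i}F.
\]
\end{lem}

\section{Main result}

\begin{thm}\label{thm:main}
Let $d\ge2$, and fix any field of coefficients. There are values
\[
\lambda_c=\lambda_1<\lambda_2<\cdots<\lambda_{d-1}=\bar\lambda_c
\]
with the following property. Let $1\le k\le d-1$ and $nr^d=\lambda\ne\lambda_k$. Then there are $c,C>0$, depending on $\lambda$, such that for all large $n$,
\begin{align}
e^{-Cn^{k/d}}&\le\PP(A_k)\le\PP(E_k)\le e^{-cn^{k/d}}&&\text{if }\lambda<\lambda_k,\label{eq:sub}\\
e^{-Cn^{(d-k)/d}}&\le1-\PP(E_k)\le1-\PP(A_k)\le e^{-cn^{(d-k)/d}}&&\text{if }\lambda>\lambda_k.\label{eq:sup}
\end{align}
\end{thm}

In \cite{BS}, $\lambda_{0,k}$ is the supremum of the $\lambda$ with $\limsup n^{-1/d}\log\PP(E_k)<0$, and $\lambda_{1,k}$ is the infimum of the $\lambda$ with $\limsup n^{-1/d}\log(1-\PP(A_k))<0$. Theorem \ref{thm:main} therefore gives $\lambda_{0,k}=\lambda_{1,k}=\lambda_k$, and contains every assertion of \cite[Conjecture 3.2]{BS}.

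\section{Proofs}

We define
\begin{equation}\label{eq:def}
\lambda_k:=\inf\Big\{\lambda:\limsup_{n\to\infty}\PP(E_k)>0\Big\}.
\end{equation}
By Theorem \ref{thm:BS}, $\lambda_1=\lambda_c$ and $\lambda_c\le\lambda_k\le\bar\lambda_c$.

It is convenient to vary the radius and the rate together. A \emph{marked process} over a region is a Poisson process $\eta$ of pairs $(x,t)$, with $x$ in the region and $t>0$, whose intensity is Lebesgue measure. Put
\[
O_a(\eta)=B_a\big(\{x:(x,t)\in\eta,\ t\le a\}\big).
\]
Over $\T_L$ this is a scaled copy of $\cO_r$, with $n=aL^d$ and $\lambda=a^{d+1}$. We treat the two phases together. In the \emph{occupied case} let $X_a=O_a$, and in the \emph{vacant case} let $X_a$ be the complement of $O_{1/a}$. In both cases $X_a$ increases with $a$. Fix a degree $1\le j\le d-1$, and write $Q_s=[-s,s]^d$. The main step is the following rerouting statement.

\begin{prop}\label{prop:reroute}
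Let $a<b$. For large $R$ there is a measurable set $\cG_R(a,b)$ of pairs of configurations over $Q_{7R}$ such that:
\begin{enumerate}
\item If $(\eta,\eta')\in\cG_R(a,b)$, and $c$ is a singular $j$-chain in $X_a(\eta)\cap Q_{5R}$ whose boundary avoids $Q_{4R}$, then $\partial c$ bounds in $X_b(\eta')\cap Q_{6R}$.
\item If $\eta,\eta'$ are marked processes over $Q_{7R}$ that agree outside $Q_R$, then $(\eta,\eta')\in\cG_R(a,b)$ with probability tending to $1$ as $R\to\infty$, uniformly in the coupling.
\end{enumerate}
\end{prop}

We prove this in Sections \ref{sec:spaces}--\ref{sec:envelope}. In Section \ref{sec:sharp} we deduce \eqref{eq:sub} and \eqref{eq:sup}. We then identify $\lambda_{d-1}$ in Section \ref{sec:top}, and prove the strict inequalities in Section \ref{sec:strict}.

\subsection{Boundary spaces}\label{sec:spaces}

We work with a fine discretization. Fix $\lambda>0$ and a large $M$, and set $p=\lambda M^{-d}$. Give the sites $x\in\Z^d$ independent uniform labels $t_x\in[0,1]$, and let $\omega_q=\{x:t_x\le q\}$. Until the end of Section \ref{sec:envelope}, all radii lie in $[M/2,2M]$ and all densities lie in $[p/2,2p]$. The integer $R$ tends to infinity, $s\in[R,2R]$ is an integer, and $w=\lfloor R/\log^6R\rfloor$. We identify a cube with its set of sites when convenient. Unless stated otherwise, constants and $o(1)$ terms may depend on $d,\lambda,M$ and on a fixed small $h>0$.

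For a cube $Q$ with integer corners and a set $X$, let $\Bd(Q,X)$ be the space of cubical $(j-1)$-chains on $\partial Q$ that bound a cubical $j$-chain whose cells lie in $Q\cap X$. For $\omega\subset\Z^d$ define
\[
U^Q_u(\omega)=\begin{cases}\Bd(Q,B_u(\omega))&\text{in the occupied case},\\ \Bd(Q,\R^d\setminus B_u(\omega))^\perp&\text{in the vacant case}.\end{cases}
\]
This space increases with $\omega$ and with $u$. Switching one site changes its dimension by at most a constant $D$. We write $U_u=U_u^{Q_{3R}}$ and $U_{u,q}=U_u(\omega_q)$. These are subspaces of a fixed space of dimension $O(R^{d-1})$.

A random subspace is \emph{$s$-exterior} if it is a finite-valued function of the labels outside $Q_s$ and of finitely many independent copies of the label field. A copy that has not yet been used is called \emph{fresh}. Our aim is to find an $R$-exterior subspace that lies between two spaces $U_{u,q}$ with nearby parameters.

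We make repeated use of two remarks. First, if $f$ is increasing in $\omega$ and may also depend on $s$-exterior subspaces, then
\begin{equation}\label{eq:russo}
\int_{q}^{q'}\sum_{x\in Q_s}\E\nabla_xf(\omega_t)\,dt\le\E f(\omega_{q'})-\E f(\omega_{q}).
\end{equation}
Indeed, the left side is the expected sum of the jumps of $f(\omega_t)$ at the times $t_x\in(q,q']$, $x\in Q_s$. Second, given nonnegative numbers indexed by $Q_s$, one of the $\lceil\log^3R\rceil$ outermost shells of width $w$ carries at most a fraction $\log^{-3}R$ of their sum. After decreasing $s$ by $O(R/\log^3R)$, this shell is $Q_s\setminus Q_{s-w}$. We call this \emph{choosing a shell}. Doing so $O(\log R)$ times decreases $s$ by $o(R)$.

The spaces $U_u$ have two further properties. The first is that a pivotal site requires a rare local event.

\begin{lem}\label{lem:local}
Let $\rho\in[20M,R]$ be an integer, and let $\cT_x$ be the event that $x$ is pivotal for $U_u^{x+Q_\rho}$. It depends only on the sites of $x+Q_{2\rho}$ other than $x$. If $x\in Q_{2R}$ is pivotal for $U_u$, then $\cT_x$ occurs. Moreover,
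\[
\int_0^1\PP(\omega_t\in\cT_0)\,dt\le C/\rho .
\]
\end{lem}

\begin{proof}
Suppose that $B_u(x)$ lies in the interior of $Q$, and that $Q\subset Q'$. Let $c$ be a chain in $Q'$, lying in the relevant phase, with boundary on $\partial Q'$. Its part $c_1$ on the cells of $Q$ has boundary on $\partial Q$. If $x$ is not pivotal for $U^Q_u$, then after switching $x$ we can replace $c_1$ by a chain in the new phase with the same boundary, while $c-c_1$ is unaffected. Thus $x$ is not pivotal for $U_u^{Q'}$.

This proves the assertion about $U_u$. It also shows that for $y\in Q_{\rho/4}$, the event $\cT_y$ makes $y$ pivotal for $U^Q_u$ with $Q=Q_{\lfloor\rho/2\rfloor}$. Since $\dim U_u^Q\le C\rho^{d-1}$, the bound follows from \eqref{eq:russo} and translation invariance.
\end{proof}

Given $u$ and $\rho$, we call a density $t$ \emph{regular} if $\PP(\omega_t\in\cT_0)\le\rho^{-1/2}$. The other densities form a set of measure $O(\rho^{-1/2})$.

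The second property is approximate invariance. A \emph{deformation} of $Q_s$ is a map $\phi=\mathrm{id}+v$, where $v$ is $(1/\log R)$-Lipschitz and vanishes outside $Q_s$. It is a bi-Lipschitz homeomorphism that preserves $Q_s$. From now on $\xi_q,\xi'_q,\xi''_q$ denote Bernoulli subsets of $Q_s$ of density $q$.

\begin{lem}\label{lem:deform}
Let $\phi$ be a deformation of $Q_s$ and $\zeta\subset\Z^d\setminus Q_s$. Let $S,S'\subset Q_s$, where $S'$ contains every site of $Q_s$ within distance $2d$ of $\phi(S)$. For large $R$, each of the following inclusions holds under a suitable coupling:
\begin{align*}
U_u(\zeta\cup\xi_q\cup S)&\subset U_{u+5d}(\zeta\cup\xi'_{q+h}\cup S'),\\
U_u(\zeta\cup(\xi_q\setminus S))&\supset U_{u-5d}(\zeta\cup(\xi'_{q-h}\setminus S')).
\end{align*}
\end{lem}

\begin{proof}
Realize $\xi_q$ as the set of sites whose centered unit cube contains a point of a Poisson process of rate $-\log(1-q)$. The image of this process under $\phi$ is Poisson, with rate at most $1+o(1)$ times as large. It can therefore be included in a process that generates $\xi'_{q+h}$. For each $x\in\zeta\cup\xi_q\cup S$ there is then an $x'\in\zeta\cup\xi'_{q+h}\cup S'$ with $|x'-\phi(x)|\le2d$. Hence the $d$-neighborhood of $\phi(B_{u+d}(x))$ lies in $B_{u+5d}(x')$.

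In the occupied case, push a chain forward by $\phi$. In the vacant case, pull it back. Its boundary on $\partial Q_{3R}$ is unchanged, and the unit cubes that meet the new chain lie in the required phase. Since singular and cellular homology agree, the boundary is filled by a cubical chain in the union of these cubes. This proves the first inclusion.

For the second, run the same argument with $\phi^{-1}$, starting from $\xi'_{q-h}$. A site $x'\in\xi'_{q-h}\setminus S'$ yields a site $x\in\xi_q$ with $|x'-\phi(x)|\le2d$, and therefore $x\notin S$.
\end{proof}

\subsection{An influence inequality for subspaces}

In this section we approximate $U_{M,q}$ by an exterior subspace, with an error that is smaller than the ambient dimension by a small power of $R$. The dependence of that power on $M$ matters, so the constants in this section depend only on $d$ and $\lambda$.

\begin{lem}\label{lem:weak}
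Let $0<\eps<1/10$ and $s\ge3R/2$, and let $Y^-\subset Y^+$ be $s$-exterior. Put $\tilde U_q=(U_{M,q}+Y^-)\cap Y^+$. For large $R$ there is an $(s-o(R))$-exterior $V$ such that
\[
\E[\tilde U_{pe^{-\eps}}:V]+\E[V:\tilde U_{pe^{\eps}}]\le R^{-\gamma}\,\E[Y^+:Y^-],\qquad\gamma=\frac{c\,\eps}{\log M}.
\]
\end{lem}

\begin{proof}
Let $V$ be $s$-exterior, and let $W_t=W(\omega_t)$ be either $\tilde U_t+V$ or $\tilde U_t\cap V$. Put $f_x=\nabla_x\dim W$ and $I(t)=\sum_{x\in Q_s}\E f_x(\omega_t)$. Take $\rho=\lfloor\sqrt R\rfloor$ and a regular $t$, and choose a shell for the numbers $\E f_x(\omega_t)$. Let $W'_t$ be obtained from $W_t$ by using fresh labels in the new cube $Q_s$, so that $W'_t$ is $s$-exterior. We claim that
\begin{equation}\label{eq:tal}
\E[W_t:W'_t]=\E[W'_t:W_t]\le\frac{C\log M}{\log R}\,tI(t).
\end{equation}

Condition on $V$, $Y^\pm$ and the labels outside $Q_s$. Let $\omega=\omega_t$, and obtain $\omega^\tau$ by resampling each site of $Q_s$ with probability $1-e^{-\tau}$. The joint law of the two states of one site is the product law plus $e^{-\tau}t(1-t)(\delta_1-\delta_0)^{\otimes2}$. The mixed second difference of $[W(\omega):W(\omega^\tau)]$ in the two states of $x$ has absolute value at most $\min(f_x(\omega),f_x(\omega^\tau))$. Therefore
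\[
\Big|\frac d{d\tau}\E[W(\omega):W(\omega^\tau)]\Big|\le te^{-\tau}\sum_{x\in Q_s}\E\sqrt{f_x(\omega)f_x(\omega^\tau)}.
\]
For $x$ in the shell, we bound the summand by $\E f_x$. For $x\in Q_{s-w}$, the function $f_x$ vanishes outside $\cT_x$, which is independent of the conditioning. By \eqref{eq:hyper}, the summand is then at most $\rho^{-\tanh(\tau/K_t)/2}\,\E f_x$. Since $K_t\le C\log M$, integrating over $\tau\in(0,\infty)$ gives \eqref{eq:tal}.

Now let $q\le q'$, and put $\alpha=\E[\tilde U_q:V]$ and $\alpha'=\E[V:\tilde U_{q'}]$. Let $\delta=C'\log M/\log R$, with $C'$ large, and take $W_t=\tilde U_t+V$. By \eqref{eq:russo} there is a regular $t\in[qe^{-\delta},q]$ with $tI(t)\le2\alpha/\delta$, so that \eqref{eq:tal} is at most $\alpha/6$. Since $\tilde U_{qe^{-\delta}}\subset W_t$ and $[W_t:\tilde U_{q'}]=[V:\tilde U_{q'}]$, we get
\[
\E[\tilde U_{qe^{-\delta}}:W'_t]\le\alpha/6,\qquad\E[W'_t:\tilde U_{q'}]\le\alpha'+\alpha/6 .
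\]
Replace $(V,q)$ by $(W'_t,qe^{-\delta})$. In the same way, using $W_t=\tilde U_t\cap V$ and $t\in[q',q'e^\delta]$, we can replace $q'$ by $q'e^\delta$ and any pair of errors $(\alpha,\alpha')$ by $(\alpha+\alpha'/6,\alpha'/6)$. The two steps together at least halve the sum of the errors. We start from $V=Y^-$ and $q=q'=p$, and repeat $\lfloor\eps/\delta\rfloor$ times.
\end{proof}

\subsection{Filling and moving blocks}

Lemma \ref{lem:weak} alone is not enough, because $\gamma$ is small and the ambient dimension is of order $R^{d-1}$. To iterate it we must reduce the ambient dimension, and this section gives two lemmas for that purpose.

Let $\rho=\lceil e^{\sqrt{\log R}}\rceil$, $\beta_0=\log^3R$ and $\Lambda=Q_{s-w}$. Cut $\Lambda$ into \emph{blocks} by a grid of mesh $2\rho$. If $T$ is a union of blocks, $|T|$ denotes the number of blocks. The first lemma says that a large deviation can be imitated by sprinkling, together with filling a deterministic set of blocks.

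\begin{lem}\label{lem:fill}
Let $G$ be an increasing function of $\xi\subset Q_s$ with $\nabla_xG\le\mathbf1_{\cT_x}$ for $x\in\Lambda$. Define $g_t$ by $g_t(\xi_t)=\E(G(\xi_t)\mid\xi_t\cap\Lambda)$. For large $R$ there is a $\kappa\ge(\log R)^{-C}$, not depending on $G$, such that
\[
\beta_0^{-1}\log\E e^{\beta_0g_q(\xi_q)}\le\max_T\big\{\E G(\xi_{q+h}\cup T)-\kappa|T|\big\},
\]
where $T$ ranges over unions of blocks.
\end{lem}

\begin{proof}
Let $m=12\cdot3^d$ and $\kappa(\beta)=\beta^m/\beta_0^{m+1}$. For $0<\beta\le\beta_0$ put
\[
\Psi_T(t,\beta)=\beta^{-1}\log\E e^{\beta g_t(\xi_t\cup T)}-\kappa(\beta)|T|.
\]
Let $F^2$ be $e^{\beta g_t(\xi_t\cup T)}$ normalized to have mean one, and let $I=\sum_{x\in\Lambda}\E\nabla_x(F^2)$. Since $g_t$ increases with $t$,
\begin{equation}\label{eq:derivs}
\beta\,\partial_t\Psi_T\ge I\ge0,\qquad\beta^2\partial_\beta\Psi_T=\Ent(F^2)-m\beta\kappa(\beta)|T|.
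\end{equation}
We claim that if $t$ is regular and $T$ maximizes $\Psi_T(t,\beta)$, then
\begin{equation}\label{eq:claim}
\Ent(F^2)\le\frac{C}{\log\rho}\,I+m\beta\kappa(\beta)|T|.
\end{equation}

By maximality, $\E F^2(\xi_t\cup S)\le e^{\beta\kappa(\beta)|S|}\le e^{|S|}$ for every union of blocks $S$. Since $F$ is increasing, Lemma \ref{lem:LSI} applies with the configurations in the blocks as variables. It gives $\Ent(F^2)\le6\sum_\Delta\E\Var_\Delta F$, where $\Delta$ ranges over the blocks. Let $\Delta^+$ be the union of $\Delta$ and the blocks that touch it. At most $3^d|T|$ blocks have $\Delta^+\cap T\ne\emptyset$, and for each of them
\[
\E\Var_\Delta F\le\E\big(F(\xi_t\cup\Delta)-F(\xi_t)\big)^2\le\E F^2(\xi_t\cup\Delta)-1\le2\beta\kappa(\beta).
\]
These blocks account for the second term in \eqref{eq:claim}.

Now suppose that $\Delta^+\cap T=\emptyset$. Let $\Pi$ be the projection onto the characters that have at most $l$ sites in $\Delta^+$. Since $\E\Var_\Delta F=\sum_{S\cap\Delta\ne\emptyset}\hat F(S)^2$,
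\begin{equation}\label{eq:block}
\E\Var_\Delta F\le\frac1l\sum_{x\in\Delta^+}\|\nabla_xF\|_2^2+\sum_{x\in\Delta}\|\Pi\nabla_xF\|_2^2 .
\end{equation}
For $x\in\Delta$, let $\chi_x=\PP(\cT_x\mid\xi_t\cap\Lambda)$. This variable depends only on the sites of $\Delta^+$, has mean at most $\rho^{-1/2}$, and bounds $\nabla_xg_t(\xi_t\cup T)$. Consequently
\[
(\nabla_xF)^2\le\min(1,\beta\chi_x)\,\nabla_x(F^2).
\]
Split $\nabla_xF=f+f'$, where $f$ is the restriction to $\{\chi_x>\rho^{-1/4}\}$. Then $\|f'\|_2^2\le\beta_0\rho^{-1/4}\,\E\nabla_x(F^2)$. For every configuration outside $\Delta^+$, the support of $f$ has probability at most $\rho^{-1/4}$. Applying \eqref{eq:hyper} in $\Delta^+$ with $\tau=K_t$ gives $\|\Pi f\|_2^2\le e^{K_tl}\rho^{-1/8}\,\E\nabla_x(F^2)$. Take $l=\lfloor\log\rho/(16K_t)\rfloor$ and sum \eqref{eq:block} over the blocks. This proves \eqref{eq:claim}.

Let $t$ run from $q$ to $q+h/2$. Let $\log\beta(t)$ decrease at a constant speed on the regular densities, and stay constant elsewhere, so that $\beta(t)$ runs from $\beta_0$ to $h/2$. The speed is $O(\log\log R)=o(\log\rho)$. By \eqref{eq:derivs} and \eqref{eq:claim}, the Lipschitz function $\max_T\Psi_T(t,\beta(t))$ has a nonnegative derivative almost everywhere. Its initial value is at least the left side in the lemma. By \eqref{eq:hoeff}, its final value is at most the right side, with $\kappa=\kappa(h/2)$.
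\end{proof}

The second lemma says that, up to a deformation, a set is almost determined by a small subset.

\begin{lem}\label{lem:move}
Let $\ell=O(\log\log R)$ be a positive integer. There is a set $\cN\subset\R^d$ of size $R^{o(1)}$ with the following property. For every set of sites $S\subset\Lambda$, there are $S_0\subset S$ with $|S_0|\le2^{-\ell}|S|$, and a deformation $\phi$ of $Q_s$, such that
\[
\phi(S)\subset(S_0\cup\{0\})+\cN .
\]
\end{lem}

\begin{proof}
Let $\delta=3^{-\ell}\log^{-8}R$. Let $\cN_0$ consist of the vectors whose coordinates are $0$ or $\pm(1+\delta)^i$, with $1\le(1+\delta)^i\le4R$. Every integer vector $z\in Q_{4R}$ is within $\delta|z|$ of $\cN_0$. Let $\cN$ be the sum of $\ell+1$ copies of $\cN_0$. Its size is at most $\exp(C(\log\log R)^2)$.

In a set with at least two points, join each point to its nearest neighbor, breaking ties by a fixed order on pairs. The result is a forest. The smaller class in a proper two-coloring has at most half the points, and contains the nearest neighbor of each remaining point. Iterating, we get $S=S^\ell\supset\cdots\supset S^0$, where a singleton is left unchanged. If $S^0=\{x\}$, put $S_0=\emptyset$ and choose $v(x)$ with $x+v(x)\in\cN_0$ and $|v(x)|\le\delta|x|$. Otherwise put $S_0=S^0$ and $v=0$ on $S^0$.

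For $x\in S^i\setminus S^{i-1}$, let $y\in S^{i-1}$ be its nearest neighbor in $S^i$. Choose $v(x)$ so that
\[
(x+v(x))-(y+v(y))\in\cN_0,\qquad|v(x)-v(y)|\le\delta|x-y|.
\]
Passing to nearest neighbors at most triples the distance between two points of $S^i$. The Lipschitz constants $L_i$ of $v$ on $S^i$ therefore satisfy $L_i\le3L_{i-1}+2\delta$, and so $L_\ell\le\log^{-8}R$. Also $|v|\le C(\ell+1)\delta R\le w/\log R$ on $S$. Set $v=0$ outside $Q_s$, extend it by Kirszbraun's theorem, and take $\phi=\mathrm{id}+v$.
\end{proof}

\subsection{Rerouting}\label{sec:envelope}

We can now reduce the ambient dimension. The next lemma says that if $U$ exceeds an exterior subspace by a small dimension, then the excess also lies in few directions.

\begin{lem}\label{lem:envelope}
Let $s\ge3R/2$, let $V$ be $s$-exterior, and let $R$ be large.
\begin{enumerate}
\item If $\alpha=\E[U_{u+5d,q+3h}:V]$, then there is an $(s-o(R))$-exterior $Y\supset V$ with $\E[Y:V]\le(1+\alpha)R^{o(1)}$ and $\E[U_{u,q}:Y]\le1/R$.
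\item If $\alpha=\E[V:U_{u-5d,q-3h}]$, then there is an $(s-o(R))$-exterior $Y\subset V$ with $\E[V:Y]\le(1+\alpha)R^{o(1)}$ and $\E[Y:U_{u,q}]\le1/R$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove the first part. The second is the same argument for $U^\perp$, viewed as an increasing function of the complement of $\omega$, using the second inclusion in Lemma \ref{lem:deform}.

Let $\delta=\log^{-2}R$. Suppose that $Y\supset V$ is $s$-exterior, that $q+2\delta\le q_0\le q+h$, and that $\nu:=\E[U_{u,q_0}:Y]\ge1/R$. Note that $\nu\le\alpha$. After choosing one shell, we will find an exterior $Y'\supset Y$ with
\begin{equation}\label{eq:step}
\E[U_{u,q_0-2\delta}:Y']\le\tfrac34\nu,\qquad\E[Y':Y]\le(1+\alpha)R^{o(1)}.
\end{equation}
Starting from $Y=V$ and $q_0=q+h$, the lemma follows after $O(\log R)$ such steps.

If $Y'=Y$ satisfies \eqref{eq:step}, there is nothing to do. Otherwise, by \eqref{eq:russo}, there is a $t\in[q_0-2\delta,q_0-\delta]$ with
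\[
\E[U_{u,t}:Y]\ge\tfrac34\nu,\qquad\sum_{x\in Q_s}\E\nabla_x[U_u:Y](\omega_t)\le\nu\log^2R .
\]
Choose a shell, so that it contributes at most $\nu/\log R$ to this sum. Let $\zeta=\omega_t\setminus Q_s$ and $\xi=\omega_t\cap Q_s$, and let $\cF$ be generated by $\zeta$ and $Y$. Let $W(\xi)$ be the image of $U_u(\zeta\cup\xi)$ in the quotient by $Y$, and put $Z=W(\xi)$. Below, $\xi'$ and $\xi''$ come from fresh labels.

\emph{Filling.} By \eqref{eq:entropy}, $\ent(Z\mid\cF)\le\nu\log^2R$. For each value of $(Z,\cF)$, the function $G=D^{-1}\dim(Z\cap W(\cdot))$ satisfies the assumptions of Lemma \ref{lem:fill}. Resampling the shell one site at a time shows that the corresponding function $g_t$ satisfies
\[
D\,\E g_t(\xi)\ge\E\dim Z-\nu/\log R .
\]
Apply \eqref{eq:DV} with $\beta=\beta_0$, conditionally on $\cF$, and then Lemma \ref{lem:fill}. We obtain a union of blocks $T$, determined by $(Z,\cF)$, such that
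\[
\E\dim\big(Z\cap W(\xi'_{t+h}\cup T)\big)-D\kappa\,\E|T|\ge\tfrac34\nu-\frac{(D+1)\nu}{\log R}\ge\tfrac23\nu .
\]
The first term is at most $\nu$, so $\E|T|\le\nu/\kappa$.

\emph{Moving.} Apply Lemma \ref{lem:move} to a set consisting of one site from each block of $T$, with $\ell=\lceil\log_2(\kappa^{-1}\log^4R)\rceil$. This gives $\phi$ and $S_0$, with $\E|S_0|\le\nu/\log^4R$. Let $S'$ be the set of sites of $Q_s$ within distance $4d\rho$ of $(S_0\cup\{0\})+\cN$. It is determined by $S_0$, has size at most $(1+|S_0|)R^{o(1)}$, and contains all the sites of $Q_s$ within $2d$ of $\phi(T)$.

Let $Z^*$ be the image of $U_{u+5d}(\zeta\cup\xi'_{t+2h}\cup S')$ in the quotient by $Y$. Lemma \ref{lem:deform}, applied for each value of $(Z,\cF)$, gives $\E\dim(Z\cap Z^*)\ge\frac23\nu$. Also, since $t+2h\le q+3h$,
\begin{equation}\label{eq:size}
\E\dim Z^*\le\alpha+D\,\E|S'|\le(1+\alpha)R^{o(1)}.
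\end{equation}

\emph{Decoupling.} Given $\cF$ and $\xi'$, the space $Z^*$ depends on $\xi$ only through $S_0$. Summing the entropies of the indicators of $\{x\in S_0\}$, we get
\[
\ent(S_0)\le C\log R\cdot\E|S_0|+R^{-2}\le C\nu/\log^3R .
\]
By \eqref{eq:DV} and \eqref{eq:hoeff} with $\beta=\delta$,
\[
\E\dim\big(W(\xi''_{t+\delta})\cap Z^*\big)\ge\E\dim\big(W(\xi)\cap Z^*\big)-D\,\ent(S_0)/\delta\ge\nu/2 .
\]
Now interchange, inside $Q_s$, the original labels and the labels that define $\xi''$. This preserves the joint law, makes $Z^*$ an $s$-exterior space, and turns $W(\xi''_{t+\delta})$ into a subspace of the image of $U_{u,q_0}$. Let $Y'$ be the preimage of this $Z^*$. Then $\E[U_{u,q_0}:Y']\le\nu/2$, which with \eqref{eq:size} proves \eqref{eq:step}.
\end{proof}

Alternating Lemmas \ref{lem:weak} and \ref{lem:envelope} removes the error altogether. The reason is that every use of Lemma \ref{lem:weak} can be made on the same interval of densities.

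\begin{lem}\label{lem:sandwich}
Let $0<\eps<1/10$, and let $M$ be large in terms of $d,\lambda,\eps$. There are $R$-exterior subspaces $V$ such that, as $R\to\infty$,
\[
\PP\big(U_{(1-\eps)M,\,pe^{-2\eps}}\subset V\subset U_{(1+\eps)M,\,pe^{2\eps}}\big)\to1 .
\]
\end{lem}

\begin{proof}
Take $\gamma<1$ from Lemma \ref{lem:weak}, and let $m=\lceil2d/\gamma\rceil$. Since $m=O(\eps^{-1}\log M)$, we have $5dm\le\eps M$ for large $M$. Choose $h>0$ with $3hm\le p(e^{-\eps}-e^{-2\eps})$, and put
\[
U_i^\pm=U_{M\pm5di,\ pe^{\pm\eps}\pm3hi}\qquad(0\le i\le m).
\]
We construct $(2R-o(R))$-exterior spaces $V_i$, with errors $\alpha_i=\E[U_i^-:V_i]+\E[V_i:U_i^+]$. Start with $V_0=0$, so that $\alpha_0\le CR^{d-1}$. Given $V_i$, Lemma \ref{lem:envelope} provides $Y^-\subset V_i\subset Y^+$ with
\[
\E[Y^+:Y^-]\le(1+\alpha_i)R^{o(1)},\qquad\E[U^-_{i+1}:Y^+]+\E[Y^-:U^+_{i+1}]\le2/R .
\]
Let $V_{i+1}$ be the space given by Lemma \ref{lem:weak}. We have $U^-_{i+1}\cap Y^+\subset\tilde U_{pe^{-\eps}}$ and $\tilde U_{pe^\eps}\subset U^+_{i+1}+Y^-$. The triangle inequality therefore gives
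\[
\alpha_{i+1}\le2/R+(1+\alpha_i)R^{-\gamma+o(1)}\le(1+\alpha_i)R^{-\gamma/2}.
\]
Hence $\alpha_m\to0$. Since $[\,\cdot:\cdot\,]$ takes integer values, we can take $V=V_m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reroute}]
Let $(a_-,a_+)$ be $(a,b)$ in the occupied case, and $(1/b,1/a)$ in the vacant case. Fix $a_*\in(a_-,a_+)$ and put $\lambda=a_*^{d+1}$. Dilate space by $M/a_*$. Give a site $x$ the uniform label $1-\exp(-(a_*/M)^dt)$, where $t$ is the least mark in the unit cube centered at $x$. Let $O^\pm(\eta)=B_{(1\pm\eps)M}(\omega_{pe^{\pm2\eps}})$. For small $\eps$ and large $M$, the $d$-neighborhood of $O_{a_-}$ lies in $O^-$, and that of $O^+$ lies in $O_{a_+}$.

Let $X^\pm$ be $O^\pm$ in the occupied case, and the complement of $O^\mp$ in the vacant case. Then every unit cube that meets $X_a$ lies in $X^-$, and $X^-\subset X^+\subset X_b$. Let $R'=\lceil MR/a_*\rceil+1$ and $Q=Q_{3R'}$. Define $\cG_R(a,b)$ as the set of pairs that agree outside the dilated copy of $Q_R$ and satisfy
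\[
\Bd(Q,X^-(\eta))\subset\Bd(Q,X^+(\eta')).
\]
Apply Lemma \ref{lem:sandwich} at scale $R'$. The spaces $U$ depend only on the labels in $Q_{4R'}$. By choosing the best value of $V$ given the labels in $Q_{4R'}\setminus Q_{R'}$, we may assume that $V$ is a function of these labels. It is then the same for $\eta$ and $\eta'$, and the second assertion follows.

For the first, let $N$ and $N'$ be the unions of the lattice cubes that meet $c$ and $\partial c$, respectively. The singular and cellular homology of $(N,N')$ agree. Hence $\partial c=\partial c_0+\partial e$, where $c_0$ is a cubical chain in $N$ with boundary in $N'$, and $e$ is a singular chain in $N'$. Since $N'$ is disjoint from $Q$, the part $c_1$ of $c_0$ in $Q$ has $\partial c_1\in\Bd(Q,X^-(\eta))$. So $\partial c_1=\partial c_1'$ for a chain $c_1'$ in $Q\cap X^+(\eta')$. The chain $c_0-c_1+e$ lies in the region where $X^-(\eta)$ and $X^-(\eta')$ coincide. Thus $c_1'+c_0-c_1+e$ is the required filling.
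\end{proof}

\subsection{Sharpness}\label{sec:sharp}

Our goal in this section is the following criterion, from which \eqref{eq:sub} and \eqref{eq:sup} follow quickly.

\begin{lem}\label{lem:criterion}
Let $a<b$. Suppose that the probability that $X_a\subset\T_L$ contains a giant $j$-cycle does not tend to $0$ as $L\to\infty$. Then there is a $c>0$ such that for all large $L'$, with probability at least $1-\exp(-cL'^{\,d-j})$, the set $X_b\subset\T_{L'}$ contains a cycle of class $e_{\{1,\dots,j\}}$ lying in the slab $\{|x_{j+1}|\le L'/10\}$.
\end{lem}

\begin{proof}
Let $m=20^d$, fix $a<a_0<\cdots<a_m<b$, and fix a large integer $K\ge m$. Put $R=L/100$. A \emph{tile} is a half-open cube of side $R$ centered at a point of $R\Z^d$. We color the tiles with $1,\dots,m$ according to their position modulo $20R$. A \emph{cell} is a cube of side $KL$ with corners in $KL\Z^d$. Distances to tiles and cells are measured in the supremum norm.

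\emph{Step 1: a reference configuration.} Call a map $\pi:\R^d\to\T_L$ \emph{admissible} if $\pi(x)=x+L\psi(x)$ modulo $L$, where each coordinate of $\psi$ is multilinear on each cell, takes integer values at the corners, and varies by at most $1$ on each cell. Then $L\psi$ is $(d/K)$-Lipschitz. Given a marked process $\eta_0$ over $\T_L$, let
\[
\eta_\pi=\{(x,t):(\pi(x),t/J_\pi(x))\in\eta_0\},
\]
where $J_\pi$ is the Jacobian, defined by one-sided derivatives on the faces of cells. For large $K$, the map $\pi$ is injective on every translate of $Q_{7R}$. The restriction of $\eta_\pi$ to such a box is therefore a marked process. For large $K$ we also have
\begin{equation}\label{eq:pull}
\pi^{-1}(X_a(\eta_0))\subset X_{a_0}(\eta_\pi).
\end{equation}

Let $\eta$ be an independent marked process. Let $\eta^i_\pi$ equal $\eta$ on the tiles of color at most $i$, and $\eta_\pi$ elsewhere. A tile of color $i$ is \emph{good} if, for every admissible $\pi$, the pair $(\eta_\pi^{i-1},\eta^i_\pi)$ belongs to $\cG_R(a_{i-1},a_i)$ after recentering at the tile. The admissible maps have a bounded number of restrictions to the relevant box. So by Proposition \ref{prop:reroute}, a tile is good with probability tending to $1$ as $L\to\infty$. The conditional probability given $\eta_0$ depends only on the position of the tile modulo $KL$, and there are $(100K)^d$ such positions.

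Let $\theta>0$ be small in terms of $d$ and $K$. By Markov's inequality, the hypothesis, and the symmetry of the coordinates, we can fix $L$ and a realization $\eta_0$ with two properties. Every tile is bad with conditional probability at most $\theta$, and $X_a(\eta_0)$ contains a $j$-cycle $z_0$ whose class has coefficient $1$ on $e_{\{1,\dots,j\}}$. We subdivide $z_0$ into simplices of diameter at most $1/2$. From now on only $\eta$ is random, and we take it over $\T_{L'}$, with $L'=NKL$ for a large integer $N$. Goodness is a local property, so its probability is unchanged.

\emph{Step 2: copying cycles.} An admissible $\pi$ that is $L'$-periodic is a covering map $\T_{L'}\to\T_L$. Let $z^0_\pi$ be the sum of all the lifts of the simplices of $z_0$, with their coefficients. By \eqref{eq:pull} it is a cycle in $X_{a_0}(\eta_\pi)$.

We obtain $z^i_\pi$ from $z^{i-1}_\pi$ as follows. For each tile of color $i$, with center $y$, let $c$ be the part of $z_\pi^{i-1}$ formed by the simplices contained in $y+Q_{5R}$. Then $\partial c$ avoids $y+Q_{4R}$. If $\partial c$ bounds in $X_{a_i}(\eta^i_\pi)\cap(y+Q_{6R})$, replace $c$ by a filling in this set whose simplices have diameter at most $1$ (see \cite[Proposition 2.21]{Ha}). The filling is chosen as a fixed function of $\partial c$ and of the set. Otherwise keep $c$.

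Let $z_\pi=z^m_\pi$ and $r_0=20mR\le KL/5$. The boxes used in one round are disjoint, and one round has range less than $20R$. Induction on the rounds gives:
\begin{itemize}
\item[(i)] $z_\pi$ is homologous to $z^0_\pi$ in $\T_{L'}$.
\item[(ii)] The coefficient of a simplex in $z_\pi$ depends on $\pi$ only through its restriction to the $r_0$-neighborhood of the simplex.
\item[(iii)] If all the tiles within $r_0$ of a simplex of $z_\pi$ are good, then the simplex lies in $X_{a_m}(\eta)$.
\end{itemize}

\emph{Step 3: avoiding the bad tiles.} Call a cell \emph{good} if all the tiles within distance $KL$ of it are good. This depends only on $\eta$ within distance $2KL$. A \emph{layer} is the set of $N^{j+1}$ cells with a given position in the coordinates $j+2,\dots,d$. The \emph{clusters} of a layer are the components of the union of its bad cells. For small $\theta$, counting paths of touching bad cells shows that all the clusters of a layer have diameter at most $L'/20$, with probability at least $1-e^{-N}$. There are $\lfloor N/6\rfloor^{d-j-1}$ independent layers. So with probability at least $1-\exp(-cN^{d-j})$ some layer has this property, and we fix one.

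Project the layer to the first $j+1$ coordinates and lift it to $\R^{j+1}$. For a corner $y$, let $\mu(y)$ be the least value of $x_{j+1}$ on the cluster containing $y$, or $y_{j+1}$ if there is no such cluster. Put $\psi_{j+1}(y)=\lfloor\mu(y)/L'\rfloor$. For $i\ge j+2$, put $\psi_i(y)=\lceil(y_i-v_i)/L'\rceil$, where the layer occupies $[v_i,v_i+KL]$ in the $i$-th coordinate. Extend these functions multilinearly to $\R^d$. Then $\psi_i$ increases by $1$ over a period $L'$ in direction $i$, and is periodic in the other directions. Also $\psi_{j+1}$ is constant on each bad cell of the layer. Therefore, a cell on which all of $\psi_{j+1},\dots,\psi_d$ are nonconstant is a good cell of the layer, and lies in $\{|x_{j+1}|\le L'/15\}$.

For $I\subset\{j+1,\dots,d\}$, let $\pi_I$ be the admissible map for which the $i$-th coordinate of $\psi$ is $\psi_i$ if $i\in I$, and $0$ otherwise. Define
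\[
z=\sum_{I\subset\{j+1,\dots,d\}}(-1)^{d-j-|I|}\,z_{\pi_I}.
\]
On a cell where $\psi_i$ is constant, $\pi_I=\pi_{I\cup\{i\}}$. By (ii), a simplex can thus appear in $z$ only if, for each $i$, it is within $r_0$ of a cell where $\psi_i$ is nonconstant. The functions $\psi_i$ depend on disjoint groups of coordinates, so the simplex is then within $r_0+1$ of a cell where all of them are nonconstant. By (iii), $z$ lies in $X_{a_m}(\eta)$, and it lies in the required slab.

It remains to find the class of $z$. The covering $\pi_I$ is homotopic to a product of coverings of circles, of degrees $n_i=NK+\mathbf1_{i\in I}$. Summing over lifts is Poincar\'e dual to the pullback in cohomology, so it sends $e_J$ to $(\prod_{i\notin J}n_i)\,e_J$. For $J=\{1,\dots,j\}$, the alternating sum of these coefficients is $((NK+1)-NK)^{d-j}=1$. Any other $J$ contains some $i>j$. Its coefficient does not depend on whether $i\in I$, so the alternating sum is $0$. By (i), the class of $z$ is $e_{\{1,\dots,j\}}$.

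Finally, any large $L'$ is within a factor $1+o(1)$ of a multiple of $KL$. Since $a_m<b$, a dilation gives the general case.
\end{proof}

\begin{proof}[Proof of \eqref{eq:sub} and \eqref{eq:sup}]
Let $\lambda>\lambda_k$. By \eqref{eq:def}, $\PP(E_k)$ does not tend to $0$ at some $\lambda'<\lambda$. Apply the occupied case of Lemma \ref{lem:criterion} with $j=k$, and permute the coordinates to obtain all the classes $e_J$. This is the upper bound in \eqref{eq:sup}.

Let $\lambda<\lambda'<\lambda_k$. At $\lambda'$ we have $\PP(E_k)\to0$, so $\PP(\bar A_{d-k})\to1$ by \eqref{eq:dual}. The vacant case of Lemma \ref{lem:criterion}, with $j=d-k$, shows that at $\lambda$ we have $\PP(E_k)=1-\PP(\bar A_{d-k})\le e^{-cn^{k/d}}$.

For the lower bounds, cut $\T^d$ into cubes of diameter between $r/2$ and $r$. The event $A_k$ occurs if each of the $O(n^{k/d})$ cubes that meet the coordinate $k$-tori contains a point. The event $E_k^c=\bar A_{d-k}$ occurs if there is no point within distance $r$ of the coordinate $(d-k)$-tori. The expected number of such points is $O(n^{(d-k)/d})$.
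\end{proof}

\subsection{Giant $(d-1)$-cycles}\label{sec:top}

\begin{lem}\label{lem:top}
We have $\lambda_{d-1}=\bar\lambda_c$.
\end{lem}

\begin{proof}
We already know that $\lambda_{d-1}\le\bar\lambda_c$. Let $\lambda>\lambda_{d-1}$. By Lemma \ref{lem:criterion} and symmetry, with probability tending to $1$, each of the $2d$ slabs $\{|x_i\pm L/4|\le L/10\}\subset\T_L$ contains an occupied cycle in the class of the coordinate torus orthogonal to direction $i$.

Suppose that a vacant path in $Q_{2L/5}$ joins the origin to the boundary, say to the face $x_i=2L/5$. Close it up by a path in $\{2L/5\le x_i\le L\}$. The resulting loop has intersection number $\pm1$ with the cycle in $\{|x_i-L/4|\le L/10\}$. It is also disjoint from that cycle, which is a contradiction. The model in $Q_{2L/5}$ has the same law as in $\R^d$. Hence the vacant component of the origin is almost surely bounded for every $\lambda>\lambda_{d-1}$, and $\bar\lambda_c\le\lambda_{d-1}$.
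\end{proof}

\subsection{Strict ordering}\label{sec:strict}

The following lemma completes the proof of Theorem \ref{thm:main}. The idea is that balls which meet in a fixed hyperplane nearly always meet in the torus at a smaller radius.

\begin{lem}\label{lem:strict}
For $1\le k\le d-2$ we have $\lambda_k<\lambda_{k+1}$.
\end{lem}

\begin{proof}
Let $\cP$ be a Poisson process in $\T_L$ of rate $\mu\in[\lambda_{k+1}/2,2\lambda_{k+1}]$. Let $H=\{x_d=0\}$, and let $u=1+\eps$ with $0<\eps\le1/10$. The constants below do not depend on $L$ or $\eps$. For $v\in[1,u]$ consider the convex sets
\[
C_x(v)=\{(y,y')\in H\times\T_L:\ |y-x|\le u,\ |y'-x|\le v,\ |y-y'|\le u\}.
\]
Let $\cE_v$ be the event that the second projection $\bigcup_{x\in\cP}C_x(v)\to\T_L$ is nonzero on $\Hg_k$. It is increasing in $\cP$ and in $v$. Put $f(\mu,v)=\PP(\cE_v)$.

If $\cE_1$ occurs, then $B_1(\cP)$ contains a giant $k$-cycle. At the other end, suppose that $A_{k+1}$ holds for $B_u(\cP)$. Then $B_u(\cP)\cap H$ contains a giant $k$-cycle. Indeed, otherwise Lemma \ref{lem:duality} in $H$ would give a vacant giant $(d-1-k)$-cycle, contradicting \eqref{eq:dual}. The diagonal map $y\mapsto(y,y)$ now shows that $\cE_u$ occurs.

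For a set $\sigma$ of small diameter, let $o(\sigma)$ and $\rad(\sigma)$ be the center and radius of its smallest enclosing ball. The center is a convex combination of points of $\sigma$ on the boundary of that ball. Hence $\sigma\subset B_u(y)$ implies
\begin{equation}\label{eq:center}
|o(\sigma)-y|^2\le u^2-\rad(\sigma)^2 .
\end{equation}
It follows that the sets $C_x(v)$, $x\in\sigma$, have a common point exactly when $\sigma\subset B_u(y)$ for some $y\in H$, and $\rad(\sigma)\le v$. By Mayer--Vietoris, the event $\cE_v$ can change with $v$ only when this nerve changes.

Suppose that $\cE_v$ first occurs at $v=t>1$. Then $t=\rad(\sigma)$ for a simplex $\sigma$ of the nerve, which we may take to have between $2$ and $d+1$ points. By \eqref{eq:center}, $o(\sigma)$ is within $2\sqrt\eps$ of $H$. Almost surely no subset of $\cP\setminus\sigma$ has the same radius, so $\cP\setminus\sigma\notin\cE_t$.

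Write $\varphi_t(x)=\PP(\cP\cup\{x\}\in\cE_t,\ \cP\notin\cE_t)$. We claim that for a fixed $\sigma$ of radius $t\in[1,u]$,
\begin{equation}\label{eq:mod}
\PP(\cP\cup\sigma\in\cE_t,\ \cP\notin\cE_t)\le C\int_{B_4(o(\sigma))}\varphi_t(x)\,dx .
\end{equation}
Cover $B_3(o(\sigma))$ by a bounded number of disjoint cubes of diameter $1/4$. Add a uniform point to each empty cube, one cube at a time. If $x\in\sigma$ and $(y,y')\in C_x(t)$, then the midpoint of $y,y'$ lies in one of these cubes, and $(y,y')\in C_{x'}(t)$ for every $x'$ in that cube. So on the event in \eqref{eq:mod}, one of the additions causes $\cE_t$ to occur. Each intermediate configuration has a bounded density with respect to the law of $\cP$, and \eqref{eq:mod} follows.

By translation invariance and scaling, the map $\sigma\mapsto(o(\sigma),\rad(\sigma))$ sends Lebesgue measure on $m$-tuples to a constant multiple of $t^{d(m-1)-1}\,do\,dt$. We integrate \eqref{eq:mod} over the tuples whose center is within $2\sqrt\eps$ of $H$. The Mecke formula and the Poisson form of Russo's formula \cite{LP} give, for $1\le v<v'\le u$,
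\[
0\le f(\mu,v')-f(\mu,v)\le C\sqrt\eps\int_v^{v'}\!\!\int_{\T_L}\varphi_t(x)\,dx\,dt=C\sqrt\eps\int_v^{v'}\partial_\mu f(\mu,t)\,dt .
\]
Thus $f$ is Lipschitz, and $\partial_vf\le C\sqrt\eps\,\partial_\mu f$ almost everywhere. Take $\mu=\lambda_{k+1}/u$. For small $\eps$ we obtain
\[
f(\mu+C\eps^{3/2},1)\ge f(\mu,u).
\]
Since $\mu u^d>\lambda_{k+1}$, the right side tends to $1$ as $L\to\infty$, by \eqref{eq:sup}. Therefore
\[
\lambda_k\le\frac{\lambda_{k+1}}{1+\eps}+C\eps^{3/2},
\]
which is less than $\lambda_{k+1}$ when $\eps$ is small.
\end{proof}

\section{Discussion}

Theorem \ref{thm:main} describes the giant cycles at every $\lambda$ other than the thresholds themselves. We close with some questions that it leaves open.

\begin{itemize}
\item We have not determined what happens at $\lambda=\lambda_k$, or the width of the critical window. We also do not know whether the logarithms of the probabilities in \eqref{eq:sub} and \eqref{eq:sup} converge after normalization.

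\item The theorem holds for every field, but for $1<k<d-1$ we do not know whether $\lambda_k$ depends on the characteristic.

\item The proof uses the continuum in Lemma \ref{lem:deform} and in the admissible maps of Lemma \ref{lem:criterion}. Lattice models have no such deformations, so the argument does not settle the convergence conjectured in \cite{DKS} for plaquettes.

\item Proposition \ref{prop:reroute} is local, and should have a version on Riemannian manifolds. Lemma \ref{lem:criterion} uses the global frame of the torus. A substitute for it would be needed to show that the $\lambda_k$ are the thresholds on general manifolds, a problem raised in \cite{BS,Go}.
\end{itemize}

\appendix
\section{An analytic supplement: proof of Lemma \ref{lem:LSI}}\label{sec:app}

The fourth-moment bound below is a case of the global hypercontractivity of \cite{KLLM,KLM}. We include a proof because we need complex noise parameters.

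Let $\E_i$ denote averaging over $y_i$. Put $\mathcal L_S=\prod_{i\in S}(1-\E_i)$ and $N_z^S=\prod_{i\in S}(\E_i+z(1-\E_i))$, and write $N_z$ when $S$ contains all the indices. If $F=\sum_TF_T$ is the Efron--Stein decomposition, then $N_zF=\sum_Tz^{|T|}F_T$ and $\sum_i\E\Var_{y_i}F=\sum_T|T|\,\|F_T\|_2^2$.

Let $a$ be a vector in a complex Hilbert space, $X$ a centered random vector, and $|z|\le1/4$. Expand the fourth power, and use $4\|a\|\|zX\|^3\le2\|a\|^2\|zX\|^2+2\|zX\|^4$. This gives
\begin{align*}
\E\|a+zX\|^4&\le\|a\|^4+8|z|^2\|a\|^2\,\E\|X\|^2+3|z|^4\,\E\|X\|^4\\
&\le\big(\E\|a+\tfrac12X\|^2\big)^2+\tfrac3{256}\,\E\|X\|^4 .
\end{align*}
Apply this to one variable at a time. At each step the Hilbert space is $L^2$ of the earlier variables for which the first term was chosen. We obtain
\[
\|N_zF\|_4^4\le\sum_S\big(\tfrac3{256}\big)^{|S|}\,\E\Big[\E\big((N^{S^c}_{1/2}\mathcal L_SF)^2\mid y_i,\,i\in S\big)^2\Big].
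\]
By the hypothesis and the triangle inequality, the inner conditional expectation is at most $(4e)^{|S|}$. Therefore, for $|z|\le1/4$,
\[
\|N_zF\|_4^4\le\sum_S\big(\tfrac{3e}{64}\big)^{|S|}\|N^{S^c}_{1/2}\mathcal L_SF\|_2^2=\sum_T\big(\tfrac{3e}{64}+\tfrac14\big)^{|T|}\|F_T\|_2^2\le1 .
\]

For $|z|=1$ we have $\|N_zF\|_2=1$. Complex interpolation between $L^2$ and $L^4$, applied to the analytic function $\zeta\mapsto N_{4^{-\zeta}}F$ on the strip $0\le\operatorname{Re}\zeta\le1$, gives
\[
\|N_{4^{-\theta}}F\|_{4/(2-\theta)}\le1\qquad(0\le\theta\le1),
\]
with equality at $\theta=0$. Differentiating at $\theta=0$ yields
\[
\tfrac14\Ent(F^2)-\log4\sum_T|T|\,\|F_T\|_2^2\le0 .
\]
Since $4\log4<6$, the lemma follows. \qed

\end{document}
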